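\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Uu}{\mathcal{U}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Bs}{Bs}

\begin{document}

\title[Ulrich bundles on Fano threefolds]{Ulrich bundles on Fano threefolds with arbitrary polarization}
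\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth complex Fano threefold carries an Ulrich bundle with respect to every very ample divisor. We deform the bundles attached to disjoint unions of rational curves by the Hartshorne--Serre correspondence, and control their cohomology by an interpolation theorem for such unions.
\end{abstract}

\maketitle

\section{Introduction}

Ulrich bundles are the vector bundles with the simplest possible cohomology. Given a very ample divisor $H$ on a smooth projective variety $X$, a non-zero bundle $\Uu$ is \emph{Ulrich} if $\Uu(-jH)$ has no cohomology for $1\le j\le \dim X$. Eisenbud and Schreyer \cite{ESW} asked whether such a bundle always exists. Over $\CC$ the answer is now known to be negative, by Anghel \cite{An} for surfaces and by Lopez \cite{Lo} in higher dimension. The problem is therefore to determine the classes of varieties for which it is positive.

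Fano threefolds have been a test case from the beginning. Projective spaces and quadrics are covered by \cite{ESW}. Threefolds of index two with their fundamental polarization are treated in \cite{Be,CFK1}. Prime Fano threefolds were settled by Ciliberto, Flamini and Knutsen \cite{CFK2}, after work of Brambilla and Faenzi \cite{BF}. However, $88$ of the $105$ families have Picard number at least two, and each of these has infinitely many non-proportional polarizations. For them there are results on some blow-ups of $\PP^3$, on scrolls and on some toric threefolds \cite{Ge,FLP,BM}. To our knowledge the general case was open even for the anticanonical embedding; see \cite[\S 1.3.7]{Va}.

The Hartshorne--Serre correspondence relates bundles on a threefold to curves on it. The dependency loci of Ulrich bundles are very special curves \cite{CFK1}, and are hard to construct directly. We apply the correspondence to general rational curves instead, and reach an Ulrich bundle after a deformation. Our main result is the following.

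\begin{theorem}\label{main}
Let $X$ be a smooth complex Fano threefold and let $H$ be any very ample divisor on $X$. Then $(X,H)$ carries an Ulrich bundle.
\end{theorem}

By \cite{ESW,ES} it follows that, in every embedding of a Fano threefold, a power of the Chow form is the determinant of a matrix of linear forms in the Pl\"ucker coordinates, and the cone of cohomology tables is that of $\PP^3$. We make no attempt to bound the rank of the bundle.

Write $-K_X=D_1+D_2$. We modify copies of $\Oo_X(-D_1)\oplus\Oo_X(-D_2)$ along rational curves, so as to obtain a sheaf with two of the three required vanishings. The Hartshorne--Serre construction shows that its deformations are closed under duality, and this gives the third. Modifications of this kind are familiar for instanton bundles \cite{Fa} and, along points, for Ulrich bundles on surfaces \cite{CH}. The model for reading generic cohomology off general curves is \cite{HH}. The main difficulty is to find curves imposing exactly the right conditions. We reduce it to a system of inequalities on their numerical class, which we solve by an induction in the spirit of the Horace method \cite{Hi}.

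The paper is organized as follows. In Section 2 we collect facts on Fano threefolds and set aside the known cases. In Section 3 we pass from interpolation to Ulrich bundles. In Section 4 we reduce interpolation to the existence of a \emph{balanced} curve class and prove the inductive step. In Sections 5 and 6 we start the induction and conclude, according to whether or not $|-K_X|$ is base point free.

\section{Preliminaries}

Throughout, $X$ is a smooth complex Fano threefold, $T=-K_X$, and $H$ is very ample. A sheaf is \emph{acyclic} if all its cohomology groups vanish. Curve classes are numerical classes with rational coefficients. A curve class is \emph{movable} if it is non-negative on all effective divisors. Nef divisors on $X$ are semiample, and the nef and effective cones are rational polyhedral. We also use the following results.

\begin{itemize}
\item[(F1)] \cite{Mo} Let $\ell$ be a minimal rational curve in an extremal ray. Either the ray is of fibre type, or the curves of class $\ell$ cover a prime divisor $E$. In the second case $E$ is a $\PP^1$-bundle over a curve with fibre $\ell$ (type E1), or $E$ is contracted to a point. We have $(T\cdot\ell,E\cdot\ell)=(1,-1)$, except for two types with $E\cong\PP^2$: type E2 with $(2,-1)$ and type E5 with $(1,-2)$. In particular, an effective divisor class without fixed components is nef.
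\item[(F2)] \cite{MM1,MM2} The system $|T|$ is base point free, unless $X$ is in the family 2-1 or is the product of $\PP^1$ and a del Pezzo surface of degree one. If $|T|$ is base point free and $\rho(X)\ge2$, then $T$ is a sum of two non-zero base point free divisors. The base of a conic bundle structure on $X$ is a del Pezzo surface.
\item[(F3)] \cite{BLRT} The cone of movable curve classes is generated by classes of free rational curves.
\item[(F4)] \cite{Ts} If $X$ contains a divisor isomorphic to $\PP^2$, then $\rho(X)\le3$.
\end{itemize}

\begin{proposition}\label{known}
Theorem \ref{main} holds in the following cases:
\begin{itemize}
\item[(i)] $\mathrm{Pic}(X)=\mathbb Z T$;
\item[(ii)] $X=\PP^1\times Z$ for a surface $Z$;
\item[(iii)] there is a $\PP^1$-bundle $g:X\to Z$ whose fibres have $H$-degree one.
\end{itemize}
\end{proposition}

\begin{proof}
(i) By \cite[\S5]{ESW} it suffices to find a bundle with the Ulrich vanishings for the ample and base point free divisor $T$. If $T$ is very ample, this is \cite[Theorem 1.3]{CFK2}. Otherwise $X$ is a double cover $y^2=f$ of $\PP^3$ or of a smooth quadric. Writing $f$ as a sum of squares, a Clifford module gives a matrix $M$ of forms with $M^2=f\cdot\mathrm{Id}$. We let $y$ act by $M$ on a sum of copies of an Ulrich bundle on the base.

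In (ii) and (iii) the surface $Z$ is del Pezzo, so it has an Ulrich bundle $\Uu_L$ for each very ample $L$ by \cite{Ca}. In (ii), with $H=\Oo(a)\boxtimes L$, take $\Oo(3a-1)\boxtimes\Uu_L$. In (iii), with $L=\det g_*\Oo_X(H)$, take $g^*(\Uu_L(-L))(H)$, as in \cite{FLP}.
\end{proof}

From now on we exclude these cases. We write $V_1$ for a del Pezzo threefold of degree one, and $G$ for the ample generator of its Picard group. The system $|G|$ has one base point and a smooth general member, and $|aG|$ is base point free for $a\ge2$. A threefold of the family 2-1 is the blow-up of $V_1$ along a smooth intersection of two members of $|G|$. If $E$ is the exceptional divisor, then $|F|=|G-E|$ is a base point free pencil and $T=F+G$. The nef cone is generated by $F,G$ and the effective cone by $F,E$.

\begin{proposition}\label{split}
We can write $T=D_1+D_2$ with $D_1,D_2$ non-zero and nef, so that:
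\begin{itemize}
\item[(i)] a general member of $|D_i|$ is smooth and irreducible, and $|D_i|$ is base point free unless $X$ is $V_1$ or is in the family 2-1;
\item[(ii)] $D_2^2\not\equiv0$;
\item[(iii)] each $H-D_i$ is nef or has no sections, and both are nef if $D_1^2\equiv0$.
\end{itemize}
\end{proposition}

\begin{proof}
Note that $H-D_i$ is nef or has no sections as soon as $D_i\cdot \ell\le1$ for all birational extremal rays. If $\rho(X)=1$, let $D_1$ be the ample generator. For the family 2-1 take $(D_1,D_2)=(F,G)$.

Suppose that $X$ has a ray of type E2, with divisor $E$. By \cite{BCW}, $X$ is the blow-up at a point of $\PP^3$, of a quadric, or of the blow-up of $\PP^3$ along a plane curve of degree at most three, the point being off the plane. Take $D_1=h-E$, where $h$ is the hyperplane class. Then $D_1$ and $D_2$ are base point free and restrict to $\Oo(1)$ on each divisor of type E2.

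Suppose that $X$ has an extremal contraction onto $\PP^1$ whose fibres are planes or quadrics. These are the families 2-18, 2-25, 2-29, 2-33 and 2-34 of \cite{MM1}. Here $T=aF+bh$ with $a\ge1$ and $b\ge2$, where $F$ is a fibre and $h$ is the pull-back of the hyperplane class of $\PP^2$, $\PP^3$ or a quadric. Take $D_1=h$.

In the remaining cases each extremal ray has $T\cdot\ell=1$, or defines a $\PP^1$-bundle with $H\cdot\ell\ge2$. So $H-T$ is nef and (iii) is automatic. Take the decomposition of (F2). If one summand has square zero, it is a multiple of a connected fibre $F$ of a morphism to $\PP^1$, and we use $(F,T-F)$ instead.
\end{proof}

We fix such a decomposition and put $\Ll_i=\Oo_X(-D_i)$, so that $\Ll_1\otimes\Ll_2=\omega_X$. If $D_1^2\equiv0$ we speak of the \emph{pencil case}; then $D_1$ is the fibre of a del Pezzo fibration over $\PP^1$. By (i) and Serre duality, $\Ll_1$ and $\Ll_2$ are acyclic. By Kodaira vanishing, $\Ll_i(H)$ has no higher cohomology. By (ii) we have $H^1(\Ll_2^{2})=0$. Likewise $H^1(\Ll_1^2)=0$, except in the pencil case, where it is $H^1(\Oo_{\PP^1}(-2))=\CC$.

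\begin{lemma}\label{nef}
Every nef divisor $P$ on $X$ is effective, and $|P|$ has no fixed component. If $P$ is big and $\Bs|T|=\emptyset$, then $\Bs|P|$ is finite.
\end{lemma}

\begin{proof}
The first assertion is clear for the family 2-1, so assume $\Bs|T|=\emptyset$.

Let $P$ be big and let $S\in|T|$ be a general K3 surface. The restriction $H^0(P)\to H^0(P|_S)$ is onto by Kawamata--Viehweg vanishing. So it suffices to show that $P|_S$ is base point free. If it is not, then by \cite{SD} it has a fixed curve, and its moving part is a multiple of an elliptic curve of $P$-degree one. The moving part of $|P|$ is then composed with a fibration in del Pezzo surfaces $F$ with $-K_F\cdot P|_F=1$. Hence $(P|_F)^2$ is odd, and the Hodge index theorem gives $K_F^2=1$. This is impossible, since $-K_F=T|_F$ is base point free.

If $P^2\equiv0$, then $P$ is trivial or comes from $\PP^1$. Assume finally that $P$ has Iitaka dimension two. Let $f:X\to Z$ be the contraction onto a surface given by an interior point of the face of nef divisors orthogonal to $P^2$. All divisors in this face are pull-backs from $Z$.

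Suppose that $f$ contracts a divisor to a point $z$. Pull back the hyperplane sections of $Z$ through $z$. The moving part of this system is nef and lies in the face. So the fixed part, which is non-zero and lies over $z$, is the pull-back of a divisor, which is absurd. Thus $f$ is equidimensional, hence a conic bundle over a smooth surface \cite[Theorem 4.1]{AW}. By (F2), $Z$ is del Pezzo, and nef divisors on $Z$ are effective without fixed components.
\end{proof}

For an effective divisor $D$ we always write $D=P+N$, with $P$ the moving part and $N$ the fixed part. By (F1), $P$ is nef. A \emph{special plane} of $D$ is a component of $N$ of type E5 on which $P$ restricts to $\Oo(1)$.

\begin{lemma}\label{fixed}
There are at most two special planes, and each is disjoint from the other components of $N$. For every movable class $\Pi$ there is an effective curve class $\gamma$ such that $\widehat\Pi=\Pi+\gamma$ is movable and $N\cdot\widehat\Pi=0$. Moreover
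$$\gamma=\gamma_0+\sum_{E\ \mathrm{special}}\tfrac12(E\cdot\Pi)\,\ell_E,$$
where $\gamma_0$ is effective, $P\cdot\gamma_0=0$, and $\ell_E$ is a line of $E$.
\end{lemma}

\begin{proof}
By Lemma \ref{nef}, $P+N'$ is not nef for $0<N'\le N$. So we can number the components $E_1,\dots,E_s$ of $N$, and choose extremal curves $\ell_i$ with exceptional divisor $E_i$, so that
$$(P+E_i+\dots+E_s)\cdot\ell_i<0 .$$
If $\ell_i$ is not of type E5, then $P\cdot\ell_i=0$ and $E_k\cdot\ell_i=0$ for $k>i$. If it is of type E5, then $P\cdot\ell_i+\sum_{k>i}E_k\cdot\ell_i\le1$.

Suppose that $E_i$ is of type E5 and meets another component $E_k$. The curves of $E_i\cap E_k$ are not in the ray of $\ell_k$, so $\ell_k$ is of type E1 and $E_i\cdot\ell_k>0$. Hence $k>i$. It follows that $k$ is unique, $P\cdot\ell_i=0$, and $E_i\cap E_k$ is a reduced line. This line has self-intersection $-2$ on $E_k$, so it is the negative section. Therefore $E_i\cdot\ell_k=1$, and $E_k$ meets no other component of type E5. We move $E_i$ to the place just before $E_k$ and replace $\ell_i$ by $\ell_i+\ell_k$.

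After these changes we have $E_i\cdot\ell_i<0$ and $E_k\cdot\ell_i=0$ for $k>i$. Every prime divisor other than $E_i$ is non-negative on $\ell_i$, and $P\cdot\ell_i=0$ unless $E_i$ is special. Now add to $\Pi$ non-negative multiples of $\ell_s,\dots,\ell_1$, in this order, so as to make the degrees on $E_s,\dots,E_1$ zero. This gives $\gamma$.

Finally, three disjoint planes of type E5 would give $\rho(X)\ge4$, contrary to (F4).
\end{proof}

\begin{remark}\label{big}
Let $D$ be big and effective, and suppose that $P$ is not big. Choose a movable class $\Pi\neq0$ with $P\cdot\Pi=0$. Then $0<D\cdot\widehat\Pi=P\cdot\gamma$, so there is a special plane $E$. Since $P|_E=\Oo(1)$, the contraction defined by $P$ maps $E$ isomorphically onto its base. Thus $P$ is the pull-back of $\Oo(1)$ under a fibration $X\to\PP^2$ with general fibre a conic. In particular $h^0(P)=3$ and $P^2\cdot T=2$.
\end{remark}

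\section{From rational curves to Ulrich bundles}

By a \emph{family} $\Cc$ we mean a dense open subset of a component of $\mathrm{Mor}(\PP^1,X)$ consisting of very free embeddings. A general member avoids any given subset of codimension two \cite[II.3.7]{Ko1}, so general members are pairwise disjoint. Non-zero nef divisors have positive degree on them. For $C\in\Cc$, let $\theta_C$ be the line bundle of degree $-1$ on $C$. It is acyclic and $\theta_C^2=\omega_C$.

\begin{definition}
Let $A\in\{D_1,D_2\}$ and assume $V=H^0(H-A)\ne0$. A family $\Cc$ \emph{interpolates} $A$ if, for some $n,M>0$ and general $C_1,\dots,C_M\in\Cc$, there is a map $\Oo_X(-A)^{\oplus n}\to\bigoplus_j\theta_{C_j}$ inducing an isomorphism
$$V^{\oplus n}\longrightarrow\bigoplus_j H^0(\theta_{C_j}(H)).$$
\end{definition}

In this situation we put $R(\Cc)=\frac{\dim V}{H\cdot C}[C]$. Comparing dimensions gives $\sum_j[C_j]=nR(\Cc)$.

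\begin{proposition}\label{serre}
Assume that each $D_i$ with $H^0(H-D_i)\neq0$ is interpolated by a family $\Cc_i$. In the pencil case assume moreover that
\begin{equation}\label{two}
D_1\cdot\big(R(\Cc_1)+R(\Cc_2)\big)>2 .
\end{equation}
Then $(X,H)$ carries an Ulrich bundle.
\end{proposition}

\begin{proof}
Taking direct sums, we may use the same $n$ for both families, with $n\ge D_1\cdot C$ for all the curves $C$ involved. Choose the curves pairwise disjoint and let $\Theta=\bigoplus_C\theta_C$. By assumption, a general map
\begin{equation}\label{map}
\Ll_1^{\oplus n}\oplus\Ll_2^{\oplus n}\longrightarrow\Theta
\end{equation}
is bijective on sections after twisting by $H$. It is surjective, because $\Theta(H)$ is globally generated. So its kernel $\Ff$ satisfies
\begin{equation}\label{plus}
\Ff\text{ and }\Ff(H)\text{ are acyclic.}
\end{equation}
For a vector bundle $\Ee$ we write $\Ee^\dagger=\Ee^\vee\otimes\omega_X$.

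\quad (a) Put $\Phi=\Hom(\Ll_1,\Theta)=\bigoplus_C\Phi_C$, where $\Phi_C=H^0(\theta_C(D_1))$. By Serre duality,
$$\Ext^2(\Theta,\Ll_2)=H^1(\Theta\otimes\Ll_1)^\vee=\Phi .$$
Outside the pencil case, choose $\varphi=(\varphi_1,\dots,\varphi_n)\in\Phi^{\oplus n}$ such that the span of the $\varphi_j$ surjects onto each $\Phi_C$.

In the pencil case we need more. Let $\xi$ generate $H^1(\Ll_1^2)$. Multiplication by $\xi$ is the connecting map of the Koszul sequence
$$0\to\Theta(-D_1)\to\Theta^{\oplus2}\to\Theta(D_1)\to0,$$
so it is an isomorphism $\Phi\to H^1(\Theta\otimes\Ll_1)=\Phi^\vee$. It defines a non-degenerate symmetric form $b$ on $\Phi$, for which the $\Phi_C$ are mutually orthogonal. By \eqref{two} we have $\dim\Phi>2n$, so the isotropic subspaces of dimension $n$ form an irreducible variety. For each $C$ one of them surjects onto $\Phi_C$: enlarge the graph of an anti-isometric embedding $\Phi_C\to\Phi_C^\perp$. Hence a general one surjects onto every $\Phi_C$. Let $\varphi$ be a basis of it.

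In both cases $\varphi:\Ll_1^{\oplus n}\to\Theta$ is surjective. Let $\Kk$ be its kernel.

\quad (b) We now perform the Hartshorne--Serre construction (cf.\ \cite{Ar}). Regard $\varphi$ as an element of $\Ext^2(\Theta,\Ll_2^{\oplus n})$. Its image in $\Ext^2(\Ll_1^{\oplus n},\Ll_2^{\oplus n})$ is zero. Indeed, this group vanishes outside the pencil case, and in the pencil case the image is the matrix $(b(\varphi_j,\varphi_k))$. So $\varphi$ comes from an extension
\begin{equation}\label{ext}
0\to\Ll_2^{\oplus n}\to\Ee\to\Kk\to0 .
\end{equation}
Applying $\mathcal Hom(-,\omega_X)$ and using $\mathcal Ext^1(\Kk,\omega_X)=\Theta$, we get
$$0\to\Ll_2^{\oplus n}\to\mathcal Hom(\Ee,\omega_X)\to\Ll_1^{\oplus n}\xrightarrow{\ \pm\varphi\ }\Theta\to\mathcal Ext^1(\Ee,\omega_X)\to0 .$$
Since $\varphi$ is surjective and $\Ee$ has projective dimension at most one, $\Ee$ is locally free. Moreover $\Ee^\dagger$ is again an extension of the form \eqref{ext}.

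\quad\emph{Claim}: The sheaf $\Ee_0=\Kk\oplus\Ll_2^{\oplus n}$ satisfies $\Ext^2(\Ee_0,\Ee_0)=0$.

\quad\emph{Proof of Claim}: We have $H^2(\Oo_X)=0$. Next, $\Ext^2(\Ll_2,\Kk)=0$, because $H^1(\Theta(D_2))=0$ and $\Ext^2(\Ll_2,\Ll_1)=H^1(\Ll_2^2)^\vee=0$. The group $\Ext^2(\Kk,\Ll_2)$ is dual to the kernel of $H^1(\Ll_1^2)^{\oplus n}\to H^1(\Theta\otimes\Ll_1)$. This kernel is zero, since in the pencil case the $\varphi_j$ are linearly independent.

Finally $\Ext^2(\Kk,\Ll_1)=H^1(\Kk\otimes\Ll_2)^\vee=0$. So $\Ext^2(\Kk,\Kk)$ is the cokernel of $\Ext^1(\Kk,\Ll_1^{\oplus n})\to\Ext^1(\Kk,\Theta)$. The connecting maps identify this map with $\Ext^2(\Theta,\Ll_1^{\oplus n})\to\Ext^2(\Theta,\Theta)$. Since $H^1(N_{C/X})=0$, on each curve the latter is the multiplication
$$(\varphi_1,\dots,\varphi_n):H^0(\theta_C(D_2))^{\oplus n}\longrightarrow H^0(\det N_{C/X})=H^0\big(\theta_C(D_1)\otimes\theta_C(D_2)\big).$$
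It is onto, because the $\varphi_j$ span $\Phi_C$ and both factors have non-negative degree. \qed

\quad (c) The coherent sheaves $\Ff$ with $\Ext^2(\Ff,\Ff)=0$ form a smooth algebraic stack. Let $\mathfrak M$ be its connected component containing $\Ee_0$; it is irreducible. Scaling the extension classes shows that $\Ee$ and $\Ee^\dagger$ both lie in $\mathfrak M$. So the involution $\dagger$ preserves the dense open substack of vector bundles in $\mathfrak M$.

The kernels of the surjections \eqref{map} form an irreducible flat family containing $\Ee_0$. Hence the open condition \eqref{plus} holds somewhere on $\mathfrak M$. A general bundle $\Ff$ in $\mathfrak M$ therefore satisfies \eqref{plus}, and so does $\Ff^\dagger$. By Serre duality $\Ff(-H)$ is acyclic too. Thus $\Ff(2H)$ is an Ulrich bundle.
\end{proof}

\section{Balanced classes}

Fix $A\in\{D_1,D_2\}$. Let $D$ be an effective divisor and let $U\subseteq H^0(D)$ be a non-zero subspace. An \emph{intermediate sheaf} for $U$ is a torsion-free quotient $\Gg$ of $U\otimes\Oo_X$ through which the evaluation $U\otimes\Oo_X\to\Oo_X(D)$ factors. Note that $U$ injects into $H^0(\Gg)$. We put
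$$w(\Gg)=c_1(\Gg)+\rk(\Gg)\,A .$$

\begin{remark}\label{det}
Let $\Gg$ be a torsion-free sheaf of rank $r\ge1$ on a smooth projective variety, generated by $U\subseteq H^0(\Gg)$. Then $|c_1(\Gg)|$ has no fixed component; in particular, on $X$ it is nef. General sections $u_1,\dots,u_{r-1}\in U$ are independent outside codimension two. So they span the kernel of $u\mapsto u\wedge u_1\wedge\dots\wedge u_{r-1}$, and
\begin{equation}\label{eqdet}
\dim U\le r-1+h^0(c_1(\Gg)).
\end{equation}
In particular $\Gg$ is trivial if $c_1(\Gg)=0$.
\end{remark}

\begin{definition}
Let $R$ be a movable class which is positive on all non-zero nef divisors. We say that $R$ is \emph{balanced for $D$} if $(D+A)\cdot R=h^0(D)$ and
$$\dim U\le w(\Gg)\cdot R$$
for all $U$ and $\Gg$ as above, with equality only if $U=H^0(D)$ and $\rk\Gg=1$.
\end{definition}

We first show that a balanced class yields interpolation. The next lemma uses the comb argument of Koll\'ar \cite{Ko2}.

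\begin{lemma}\label{comb}
Let $R\ne0$ be a movable class. There is a movable class $\beta$ such that, for arbitrarily large $m$, some family $\Cc$ has class $mR+\beta$ and an evaluation map $\PP^1\times\Cc\to X$ with irreducible general fibre.
\end{lemma}

\begin{proof}
By (F3), a multiple of $R$ is a sum $\alpha_1+\dots+\alpha_s$ of classes of free rational curves. Let $\alpha_0$ be the class of a very free rational curve. Let $K=\CC(X)$ and let $x\in X(K)$ be the generic point. Over a finite extension $K_i$ of $K$ there is a free map $f_i$ of class $\alpha_i$ with $f_i(0)=x$, very free for $i=0$. Let $e$ be a common multiple of the degrees $[K_i:K]$.

Given $k\ge1$, start from the constant map $\PP^1_K\to x$. Attach $e/[K_0:K]$ copies of $f_0$ and $ke/[K_i:K]$ copies of $f_i$ for $i\ge1$, at distinct closed points with the corresponding residue fields. Mark one more $K$-point of $\PP^1_K$. We get a $K$-point of the generic fibre of $\mathrm{ev}:\overline{\Mm}_{0,1}(X)\to X$, of class $e\alpha_0+ke\sum_{i\ge1}\alpha_i$.

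The teeth are free, so $\mathrm{ev}$ is smooth at this point. Consider the component of the smooth locus of $\mathrm{ev}$ containing it. Its generic fibre is smooth and connected and has a rational point, so it is geometrically irreducible. Its general member is a smoothing of the comb. This curve is very free, hence embedded \cite[II.3.14]{Ko1}. Take $\beta=e\alpha_0$.
\end{proof}

Now let $D=H-A$, $V=H^0(D)$ and $v=\dim V$. For $C\in\Cc$ put $\Phi_C=H^0(\theta_C(A))$ and $W_C=H^0(\theta_C(H))$. For $U\subseteq V$, let $U\Phi_C\subseteq W_C$ be the span of the products. The following is a Grauert--M\"ulich argument for free curves; compare \cite{PRT}.

\begin{lemma}\label{gm}
Let $\Cc$ be as in Lemma \ref{comb} and let $0\ne U\subseteq V$. There is an intermediate sheaf $\Gg$ for $U$ such that a general $C\in\Cc$ satisfies
$$\dim U\Phi_C\ge w(\Gg)\cdot C-v^2 ,$$
and $\dim U\Phi_C=w(\Gg)\cdot C$ if $\rk\Gg=1$.
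\end{lemma}

\begin{proof}
Let $\Mm$ be the kernel of $U\otimes\Oo_X\to\Oo_X(D)$, of rank $s=\dim U-1$. Let $m_1\ge\dots\ge m_s$ be the splitting type of $\Mm(A)$ on a general $C$. Then
$$\dim U\Phi_C=(s+1)A\cdot C-\sum_i\max(m_i,0).$$
Let $j$ be the largest index such that $m_j\ge0$ and either $j=s$ or $m_j\ge m_{j+1}+2$. Put $j=0$ if there is none. Then $m_i<s$ for all $i>j$.

The first $j$ summands define a subbundle of the pull-back of $\Mm(A)$ to $\PP^1\times\Cc$, after shrinking $\Cc$. We show that it descends to $X$. On $\PP^1\times\{f\}$, the relative tangent bundle of the evaluation map is an extension of $T_{\PP^1}$ by the kernel of $H^0(f^*T_X)\otimes\Oo\to f^*T_X$. So its summands have degree at least $-1$. The bundle of homomorphisms from the subbundle to the quotient has summands of degree at most $-2$. Hence the induced map to the Grassmann bundle of $\Mm$ has zero differential along the fibres of the evaluation map.

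The general fibre is irreducible, so the subbundle comes from $\Mm'(A)$ for a saturated subsheaf $\Mm'\subseteq\Mm$ of rank $j$. Put $\Gg=(U\otimes\Oo_X)/\Mm'$. Then
$$\dim U\Phi_C=w(\Gg)\cdot C-\sum_{i>j}\max(m_i,0),$$
and $\rk\Gg=1$ exactly when $j=s$.
\end{proof}

\begin{proposition}\label{interp}
Assume that $D=H-A$ is nef and that $R$ is balanced for $D$. Then $A$ is interpolated by families $\Cc$ with $R(\Cc)$ arbitrarily close to $R$.
\end{proposition}

\begin{proof}
Choose $q>0$ with $qR$ integral. Take $\Cc$ as in Lemma \ref{comb}, with $m/q>v^2+H\cdot\beta$. Then $d=\dim W_C=mv+H\cdot\beta$, and $R(\Cc)$ tends to $R$ as $m$ grows.

Let $U$ and $\Gg$ be as in Lemma \ref{gm}. Unless $U=V$ and $\rk\Gg=1$, we have $w(\Gg)\cdot R\ge\dim U+1/q$, and hence
\begin{equation}\label{strict}
\dim U\Phi_C\ge m\dim U+m/q-v^2>\frac dv\dim U
\end{equation}
for general $C$. For $U=V$ this is impossible. So in that case $\rk\Gg=1$, and $c_1(\Gg)=D$ by Lemma \ref{nef}. Thus $V\Phi_C=W_C$.

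For a fixed proper subspace $U\ne0$, the inequality $\dim U\Phi_C>\frac dv\dim U$ fails only on a proper closed subset of $\Cc$. The Grassmannians of $V$ have dimension less than $v^2$. So, by a dimension count, for general $C_1,\dots,C_M$ each such $U$ violates it on at most $v^2$ of the curves. For $M\gg0$ we conclude that
$$\sum_j\dim U\Phi_{C_j}\ge\frac{Md}{v}\dim U\qquad\text{for all }U\subseteq V.$$

This says that the Kronecker module $V\otimes\bigoplus_j\Phi_{C_j}\to\bigoplus_jW_{C_j}$ is semistable. By \cite{Ki}, a semi-invariant of positive degree does not vanish on it. By \cite{DW,SV}, the semi-invariants are spanned by the determinants of the maps
$$\sum_a\varphi_a\otimes B_a:\ V\otimes\CC^n\longrightarrow\Big(\bigoplus_jW_{C_j}\Big)\otimes\CC^{n'},$$
where $\varphi_a\in\bigoplus_j\Phi_{C_j}$ and the $B_a$ are constant matrices. So one of these maps is an isomorphism. This is the required isomorphism for the $Mn'$ curves obtained by repeating each $C_j$ exactly $n'$ times. Being an isomorphism is an open condition on the curves and the sections, so it also holds for $Mn'$ general curves.
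\end{proof}

We construct balanced classes by induction, using two estimates. The class $\widehat\Pi$ is always taken with respect to the divisor $D=P+N$ under consideration.

\begin{lemma}\label{surface}
Let $D$ be effective, let $Z\in\{A,T\}$, and let $S\in|Z|$ be general. Assume that $|P|_S|$ contains a smooth irreducible curve $\Gamma$ with $\Gamma^2>0$. Put $\Pi=P\cdot Z$ and $c=(\chi(P|_S)-1)/(D\cdot\widehat\Pi)$. Then every nef divisor $\Delta$ with $\Delta\cdot\widehat\Pi<D\cdot\widehat\Pi$ satisfies
$$h^0(\Delta|_S)\le1+c\,\Delta\cdot\widehat\Pi .$$
\end{lemma}

\begin{proof}
Let $q=\Gamma^2$ and let $g$ be the genus of $\Gamma$. For a special plane $E$ we have $E\cdot\Pi=Z\cdot\ell_E\le1$. So Lemma \ref{fixed} gives $q\le D\cdot\widehat\Pi\le q+1$.

If $Z=T$, then $\chi(P|_S)=2+q/2$ and $g=1+q/2$. If $Z=A$, then $\chi(P|_S)=1+(q+b)/2$ and $g=1+(q-b)/2$, where $b=P\cdot D_1\cdot D_2\ge1$. In both cases $\chi(P|_S)-1\ge\max\{(q+1)/2,\ q-g+1\}$. Hence
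$$c\ge\max\{1/2,\ 1-g/q\}.$$

Put $y=\Delta\cdot\Gamma$. Then $y\le\Delta\cdot\widehat\Pi<q+1$, so $y\le q$. Suppose that $\Delta|_S\sim P|_S$. Then $y=q$, and $\Delta\cdot\ell_E=1$ for each special plane meeting $S$. This gives $\Delta\cdot\widehat\Pi\ge D\cdot\widehat\Pi$, which is excluded.

It follows that $(\Delta-P)|_S$ is not effective. Indeed, a non-zero effective divisor $\Xi$ in this class would have $\Gamma\cdot\Xi=0$. The Hodge index theorem would then give $\Delta\cdot\Xi=\Xi^2<0$, whereas $\Delta$ is nef. By Clifford's theorem and Riemann--Roch,
$$h^0(\Delta|_S)\le h^0(\Delta|_\Gamma)\le1+\max\{y/2,\ y-g\}\le1+cy .\qedhere$$
\end{proof}

\begin{remark}\label{convex}
Let $r\ge1$, $u\le v$ and $u\le r+cy$. Let $1<\kappa\le v$ and $\lambda=c(v-\kappa)/(v-1)$. Then
$$u\le\kappa r+\lambda y,$$
with equality only if $u=v$ and $r=1$. Indeed, this is a convex combination of $u\le r+cy$ and $u\le vr$, in which the second inequality has positive weight.
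\end{remark}

\begin{proposition}\label{step}
Assume that $D-A$ is effective and has a balanced class $R_1$ with $A\cdot R_1>1$. Assume that the moving part $P$ of $D$ is big, and that $P|_S$ is base point free for general $S\in|A|$. Then $D$ has a balanced class $R$ with $A\cdot R\ge A\cdot R_1$.
\end{proposition}

\begin{proof}
\quad (a) By Kawamata--Viehweg vanishing, $P$ and $P-A$ have no higher cohomology. Hence
$$v:=h^0(D)-h^0(D-A)=\chi(P|_S).$$
We have $h^0(D-2A)\le(D-A)\cdot R_1$. This is clear if the left side is zero. Otherwise apply the definition of a balanced class to $H^0(D-2A)\subset H^0(D-A)$ and the rank one sheaf it generates. Since $D\cdot R_1=h^0(D-A)$, we get
$$A\cdot R_1\le h^0(D-A)-h^0(D-2A)\le v .$$
For the last inequality, multiply the restrictions to $S$ by a section of $A$ not vanishing on $S$.

Put $\Pi=P\cdot A$. Define $\lambda\ge0$ by $A\cdot R_1+\lambda(D+A)\cdot\widehat\Pi=v$, and set
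$$R=R_1+\lambda\widehat\Pi,\qquad\kappa=A\cdot R .$$
Then $(D+A)\cdot R=h^0(D)$ and $1<A\cdot R_1\le\kappa\le v$. Moreover $\lambda=c(v-\kappa)/(v-1)$, with $c$ as in Lemma \ref{surface}.

\quad (b) Let $\Gg$ be an intermediate sheaf for $U\subseteq H^0(D)$, of rank $r$, and put $\Delta=c_1(\Gg)$. Choose $S\in|A|$ general. Let $U_1\subset U$ consist of the sections of $D$ vanishing on $S$, and put $U_0=U/U_1\ne0$. Let $\Gg_1\subseteq\Gg$ be the subsheaf generated by $U_1$, of rank $r_1$. It is zero, or it is an intermediate sheaf for $U_1\subseteq H^0(D-A)$. So
\begin{equation}\label{e1}
\dim U_1\le w(\Gg_1)\cdot R_1 .
\end{equation}

Let $\Gg_0$ be the quotient of $(\Gg/\Gg_1)|_S$ by its torsion, and let $r_0$ be its rank. The sheaf $\Gg_0$ maps to $\Oo_S(D)$, so $U_0$ injects into $H^0(\Gg_0)$ and $1\le r_0\le r$. Wedging with $r-r_0$ general sections from $U_1$ shows that $\Delta|_S-c_1(\Gg_0)$ is effective. By \eqref{eqdet},
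$$\dim U_0\le\min\{v,\ r_0-1+h^0(\Delta|_S)\}.$$
Hence $\dim U_0\le r_0+c\,\Delta\cdot\widehat\Pi$. This follows from the first bound if $\Delta\cdot\widehat\Pi\ge D\cdot\widehat\Pi$, and from the second and Lemma \ref{surface} otherwise. Remark \ref{convex} gives
\begin{equation}\label{e0}
\dim U_0\le\kappa r_0+\lambda\,\Delta\cdot\widehat\Pi\le r_0\,A\cdot R_1+\lambda\,w(\Gg)\cdot\widehat\Pi ,
\end{equation}
and the first inequality is strict unless $\dim U_0=v$.

Let $\Qq$ be the quotient of $\Gg/\Gg_1$ by its torsion. At the generic point of $S$, the module $\Gg/\Gg_1$ has rank $r-r_1$ and needs $r_0$ generators. So its torsion has length at least $r_0-r+r_1$. Therefore
\begin{equation}\label{e2}
w(\Gg)=w(\Gg_1)+r_0A+c_1(\Qq)+B
\end{equation}
with $B$ effective and $c_1(\Qq)$ nef. Intersecting \eqref{e2} with $R_1$ and using \eqref{e1} and \eqref{e0}, we obtain $\dim U\le w(\Gg)\cdot R$.

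\quad (c) Assume that equality holds. Then $c_1(\Qq)\cdot R_1=0$, so $c_1(\Qq)=0$ and $\Qq$ is trivial. If $\Qq\ne0$, then $\Gg=\Gg'\oplus\Oo_X$, with $\Gg'$ generated by a hyperplane of $U$. Step (b) applied to $\Gg'$ gives $w(\Gg)\cdot R\ge\dim U-1+\kappa>\dim U$, a contradiction.

So $r=r_1$, and in particular $U_1\neq0$. Equality in \eqref{e1} gives $U_1=H^0(D-A)$ and $r=1$. Equality in \eqref{e0} gives $\dim U_0=v$. Thus $U=H^0(D)$.
\end{proof}

\section{Case of $\Bs|-K_X|=\emptyset$}

\begin{proposition}\label{free}
Assume $\Bs|T|=\emptyset$. Let $A\in\{D_1,D_2\}$ with $H-A$ nef, and let $\delta>0$. Then $H-A$ has a balanced class $R$. If $A^2\equiv0$, we can choose it with $A\cdot R>2-\delta$.
\end{proposition}

\begin{proof}
If $H=A$, the multiple $R$ of $T^2$ with $A\cdot R=1$ is balanced. Otherwise $h^0(H-A)\ge2$ by Lemma \ref{nef}. Let $m\ge1$ be the largest integer with $h^0(H-mA)\ge2$.

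We check the geometric hypotheses of Proposition \ref{step} for $H-kA$ with $1\le k<m$. This divisor is big, because $H$ is ample and $H-(k+1)A$ is effective. Its space of sections contains the product of two pencils. So if this space has dimension three, it maps $X$ into a conic. By Remark \ref{big}, the moving part is big. It is base point free on a general member of $|A|$. This follows from Lemma \ref{nef} if $|A|$ is base point free, and on $V_1$ the moving part is $aG$ with $a\ge2$.

So it suffices to find a balanced class $R$ for $D=H-mA$ with $A\cdot R>1$, and with $A\cdot R>2-\delta$ if $A^2\equiv0$. Put $v=h^0(D)\ge2$ and $e=h^0(D-A)\in\{0,1\}$.

\quad (a) Assume that $D$ is not big. There is a movable class $\sigma\ne0$ with $D\cdot\sigma=0$. Since $H$ is ample, $A\cdot\sigma>0$, and we normalize $A\cdot\sigma=v$. Let $\beta$ be the multiple of $\widehat{T^2}$ with $(D+A)\cdot\beta=v$. Put $R=(1-\eta)\sigma+\eta\beta$ for a small rational $\eta>0$.

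Then $(D+A)\cdot R=v$ and $N\cdot R=0$, and $R$ is positive on non-zero nef divisors. Every intermediate sheaf has $w(\Gg)\cdot R\ge(1-\eta)v\rk\Gg$. This exceeds $\dim U$, unless $U=H^0(D)$ and $\rk\Gg=1$. In that case $c_1(\Gg)=P$ and $w(\Gg)\cdot R=v$. So $R$ is balanced, and $A\cdot R\ge2(1-\eta)$.

\quad (b) Assume that $D$ is big. Since $h^0(T-A)\ge2>e$, the divisor $D-T$ is not effective. So $H^0(D)$ injects into $H^0(D|_S)$ for a general K3 surface $S\in|T|$. By Lemma \ref{nef} and Remark \ref{big}, $P|_S$ is big and base point free, and all its sections extend to $X$. Hence
$$v=2+p/2,\qquad p=P^2\cdot T .$$
Put $\Pi=P\cdot T$ and $c=(v-1)/(D\cdot\widehat\Pi)$. Applying \eqref{eqdet} on $S$ and Lemma \ref{surface}, as in the proof of Proposition \ref{step}, we get
\begin{equation}\label{base}
\dim U\le\rk\Gg+c\,c_1(\Gg)\cdot\widehat\Pi
\end{equation}
for all $U$ and $\Gg$. Let $R$ be the multiple of $\widehat\Pi$ with $(D+A)\cdot R=v$. With $a=A\cdot\widehat\Pi$, we have
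\begin{equation}\label{kappa}
A\cdot R=\frac{va}{D\cdot\widehat\Pi+a}.
\end{equation}
By \eqref{base} and Remark \ref{convex}, $R$ is balanced as soon as $A\cdot R>1$.

Put $t=A\cdot P\cdot T$. Then $t\ge2$, because $|A|$ cuts a moving linear series on a smooth curve of $|P|_S|$, which has genus at least two. Since $a\ge t\ge2$ and $D\cdot\widehat\Pi\le p+1$, we get $A\cdot R>1$.

\quad (c) It remains to improve this to $A\cdot R\ge2$ when $D$ is big and $A^2\equiv0$. Write $F=A$ and $B=T-F$; both are base point free. A plane of type E5 lies in a fibre of $|F|$, so $D$ is positive on its lines. On the other hand $D$ is negative on the lines of a special plane, by Lemma \ref{fixed}. So there is no special plane. Thus $P$ is big, and $D\cdot\widehat\Pi=P\cdot\Pi$ for every $\Pi$. If $t\ge4$, then \eqref{kappa} gives $A\cdot R\ge2$.

Assume $t\le3$. Put $d=P^3$ and $f=P^2\cdot F$. On the del Pezzo surface $F$ we have $K_F^2\ge2$. So the Hodge index theorem gives $0<2f\le t^2$, while adjunction gives $f\equiv t\pmod 2$. Hence $(t,f)$ is $(2,2)$, $(3,1)$ or $(3,3)$. Restriction to $F$ gives $v=e+1+(f+t)/2$, that is,
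$$P^2\cdot B=p-f=t-2+2e .$$
Let $\Gamma$ be the intersection of two general members of $|P|$. It is an integral curve, since $\Bs|P|$ is finite. If $F\cdot\Gamma=1$ or $B\cdot\Gamma=1$, then $\Gamma\cong\PP^1$, and adjunction gives $p=2d+2$.

\quad\emph{Claim}: We have $d\le v-1$ and $4d\le fp$.

\quad\emph{Proof of Claim}: If $e=0$, then $P^2\cdot B>0$ forces $t=3$ and $B\cdot\Gamma=1$. So $2d+2=p=f+1$, and $(f,p,d)=(3,4,1)$.

Let $e=1$. Then $P-F$ is effective, so $P\cdot B^2\ge F\cdot B^2=K_F^2\ge2$. The Hodge inequality $(P^3)(P\cdot B^2)\le(P^2\cdot B)^2$ gives $2d\le t^2$. If $(t,f)=(2,2)$, then $p=4$ and $d\le2$. If $(t,f)=(3,3)$, then $p=6$ and $d\le4$. If $(t,f)=(3,1)$, then $p=4$, and $d=1$ because $F\cdot\Gamma=1$. The claim holds in all cases. \qed

Now take $\Pi=P^2$, so that $D\cdot\widehat\Pi=d$ and $c=(v-1)/d\ge1$. If $\Delta$ is nef and $\Delta\cdot\Gamma<d$, then $\Delta-P$ has no sections on $X$ or on a general member of $|P|$. So $h^0(\Delta)\le h^0(\Delta|_\Gamma)\le1+\Delta\cdot\Gamma$. Together with \eqref{eqdet} and $\dim U\le v$, this proves \eqref{base} for the new $\Pi$. The corresponding class $R$ has $A\cdot R\ge vf/(d+f)\ge2$ by the Claim, and so it is balanced.
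\end{proof}

\section{Case of $\Bs|-K_X|\neq\emptyset$}

By (F2) and Proposition \ref{known}, only the family 2-1 is left. Here $(D_1,D_2)=(F,G)$ and $G^3=G^2\cdot F=1$. We have $h^0(2G)=7$, and $h^0(G+jF)=2j+3$ for $j\ge0$. Write $H=aG+bF$. Then $b\ge1$, and $a\ge2$ because $H|_F=-aK_F$ is very ample.

\begin{proposition}\label{last}
For $X$ in the family 2-1 and $A\in\{F,G\}$, the divisor $H-A$ has a balanced class $R$ with $A\cdot R\ge2$.
\end{proposition}

\begin{proof}
Divisors $iG+jF$ with $i\ge2$ and $j\ge0$ are big and base point free. So by Proposition \ref{step} it suffices to treat the divisors $D=H-mA$ below. For an intermediate sheaf $\Gg$ of rank $r$, write $c_1(\Gg)=iG+jF$ with $i,j\ge0$. We bound $\dim U$ by \eqref{eqdet} and by $h^0(D)$.

\quad (a) Let $A=F$ and $D=aG-(a-2)F=2G+(a-2)E$, so that $h^0(D)=7$. Take $R=\frac73G^2$. Then $(D+F)\cdot R=7$ and $w(\Gg)\cdot R=\frac73(i+j+r)$.

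If $i+j+r$ is $1$ or $2$, then $\dim U$ is at most $1$ or $3$, respectively. If $i+j+r=3$ and $r\ge2$, then $\dim U\le4$. In the other cases $w(\Gg)\cdot R\ge7$, with equality only if $r=1$. So $R$ is balanced.

\quad (b) Let $A=G$ and $D=G+bF$, so that $h^0(D)=2b+3$. Define $R$ by $G\cdot R=b+1$ and $F\cdot R=1/b$. It is movable, $(D+G)\cdot R=2b+3$, and
$$w(\Gg)\cdot R=(i+r)(b+1)+j/b .$$
If $i+r\ge3$, or if $i+r=2$ and $j>b$, this exceeds $2b+3$.

If $i+r=2$ and $j<b$, then $\dim U\le2b+1$. If $i+r=2$ and $j=b$, then $w(\Gg)\cdot R=2b+3$, and $r=2$ would give $\dim U\le b+2$.

If $i+r=1$, then $\Gg\subseteq\Oo_X(D)$, so $D-jF$ is effective and $j\le b+1$. Hence $\dim U\le j+1<b+1+j/b$. So $R$ is balanced.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{known} we may assume that $T=D_1+D_2$ as in Proposition \ref{split}. Each $H-D_i$ which has sections is nef. By Propositions \ref{free} and \ref{last} it has a balanced class $R_i$.

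In the pencil case both classes exist. Since $D_1\cdot R_2>0$, we can choose $R_1$ with $D_1\cdot(R_1+R_2)>2$. Proposition \ref{interp} gives interpolating families with $R(\Cc_i)$ close to $R_i$, so that \eqref{two} holds in the pencil case. We conclude by Proposition \ref{serre}.
\end{proof}

\end{document}
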